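\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ex}{\mathbb{E}}

\title{Induced-Minor-Free Graphs:\\ Tight Separator Theorem and Star-Based Separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a graph $H$ with $h$ vertices and $e$ edges, let $\kappa(H)=h+e\log(h^2/e)$.
We prove that every $m$-edge graph excluding $H$ as an induced minor has a balanced separator of size $\OO(\sqrt{\kappa(H)\cdot m})$, and that such a separator or a model of $H$ can be found in randomized polynomial time.
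As a function of $h$, $e$, and $m$, this is optimal up to a constant factor.
It improves the separator theorem of Korhonen and Lokshtanov and its recent strengthening by Davies, Rz\k{a}\.zewski, Spalding-Jamieson, and Walczak.
By a non-algorithmic argument we also obtain the optimal bound $\OO(h\sqrt m)$ for graphs that exclude the $1$-subdivision of $K_h$ as an induced minor.

Our algorithm also finds, in every $n$-vertex $H$-induced-minor-free graph, a set of $\OO(\sqrt{\kappa(H)\cdot n})$ vertices whose closed neighborhood is a balanced separator.
This proves the conjecture that induced-minor-free graphs have star-based separators of size $\OO_H(\sqrt n)$, which was open even for string graphs.
\end{abstract}

\section{Introduction}
An \emph{induced minor} of a graph $G$ is a graph obtained from an induced subgraph of $G$ by contracting edges.
Classes that exclude an induced minor include all proper minor-closed classes, and also dense classes such as string graphs.
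Throughout, $G$ has $n$ vertices and $m\ge1$ edges, the excluded graph $H$ has $h$ vertices and $e$ edges, and $\dot H$ is obtained from $H$ by subdividing each edge once.

Korhonen and Lokshtanov~\cite{KL} gave the first separator theorem for $H$-induced-minor-free graphs, with the bound $\OO(\min(\log n,h^2)\cdot\sqrt{(h+e)m})$.
The term $h^2$ came from work of Lee~\cite{Lee} in which an error was later found.
Davies, Rz\k{a}\.zewski, Spalding-Jamieson, and Walczak~\cite{DRSW} repaired the theorem and improved it to $\OO(h\log h\cdot\sqrt m)$ for $\dot K_h$-induced-minor-free graphs.
For general $H$ the resulting bound is $\OO(\log(h+e)\cdot\sqrt{(h+e)m})$; see Le and Spalding-Jamieson~\cite{LS}, who study linear-time algorithms.
These bounds are based on concurrent flows, and the logarithmic factor is the flow-cut gap.

For ordinary minors this barrier was first passed by Le~\cite{Le}.
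The optimal bound $\OO(h\sqrt n)$, conjectured by Alon, Seymour, and Thomas~\cite{AST}, was then proved by Lin~\cite{Lin} and by Conroy, Le, and Spalding-Jamieson~\cite{CLS}.
The latter authors asked whether their method can improve separators also for induced minors.
Our first result gives the optimal bound in that setting.
Define
\[
\kappa(H)=h+e\log(h^2/e),
\]
where the second term is $0$ when $e=0$.

\begin{theorem}\label{thm:sep}
There is a randomized polynomial-time algorithm that, for input graphs $G$ and $H$, finds an induced minor model of $H$ in $G$ or a balanced separator of $G$ of size $\OO(\sqrt{\kappa(H)\cdot m})$.
\end{theorem}

The bound is always $\OO(h\sqrt m)$ and always $\OO(\sqrt{(h+e)\log(2h)\cdot m})$.
Thus it saves a factor of order $\sqrt{\log h}$ for every $H$, and $\log h$ for dense $H$.
No further saving in terms of $h$ and $e$ is possible.

\begin{theorem}\label{thm:lower}
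Let $h$ be sufficiently large, $0\le e\le\binom h2$, and $\kappa=h+e\log(h^2/e)$.
There is a graph $H$ with $h$ vertices and at most $e$ edges such that for every integer $t\ge1$, some $H$-induced-minor-free graph has $\Theta(\kappa t^2)$ edges and only balanced separators of size $\Omega(\kappa t)$.
For $t=1$ this graph is cubic.
\end{theorem}

Every $h$-vertex graph is an induced minor of $\dot K_h$, so excluding $\dot K_h$ is the natural counterpart of excluding a $K_h$ minor.
Theorem~\ref{thm:sep} gives $\OO(h\sqrt{m\log h})$ in this case.
Our second result removes the logarithm by showing that subdividing $H$ costs nothing.

\begin{theorem}\label{thm:subdiv}
If $H$ has no isolated vertices, then every $\dot H$-induced-minor-free graph has a balanced separator of size $\OO(\sqrt{\kappa(H)\cdot m})$.
In particular, $\dot K_h$-induced-minor-free graphs have balanced separators of size $\OO(h\sqrt m)$.
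\end{theorem}

This is tight by Theorem~\ref{thm:lower}.
The bound $\OO(h\sqrt m)$ applies to region intersection graphs over $K_h$-minor-free graphs, as they exclude $\dot K_h$ as an induced minor~\cite{Lee,DRSW}.

Cliques show that no bound sublinear in $n$ is possible.
One may instead count the stars needed to cover a separator, as proposed by de Berg, Jansen, and Lamme~\cite{BJL}.
It has been conjectured that $\OO_H(\sqrt n)$ stars suffice in $H$-induced-minor-free graphs (\cite{BJL,BLPP}; see \cite[Conjecture~2]{FKLL}).
The best previous bound, also for string graphs, is $\OO(h\sqrt{n\log n})$, due to Filtser, Karol, Le, and Lehner~\cite{FKLL}.
We prove the conjecture.

\begin{theorem}\label{thm:stars}
There is a randomized polynomial-time algorithm that, for input graphs $G$ and $H$, finds an induced minor model of $H$ in $G$ or a set $D$ of $\OO(\sqrt{\kappa(H)\cdot n})$ vertices such that $N[D]$ is a balanced separator of $G$.
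\end{theorem}

The cubic graphs of Theorem~\ref{thm:lower} show that the coefficient of $\sqrt n$ is optimal in terms of $h$ and $e$.
Theorems~\ref{thm:sep} and~\ref{thm:stars} are special cases of one weighted statement.

\begin{theorem}\label{thm:weighted}
There is a randomized polynomial-time algorithm that, for input graphs $G$ and $H$ and weights $w\colon V(G)\to\mathbb Q_{>0}$, finds an induced minor model of $H$ in $G$ or sets $D,Z\subseteq V(G)$ such that $N[D]\cup Z$ is a balanced separator, $w(D)=\OO(\kappa(H))$, and $|Z|=\OO(w(V(G)))$.
\end{theorem}

\paragraph{Organization.}
Section~\ref{sec:overview} sketches the proofs and Section~\ref{sec:prelim} fixes notation.
Theorems~\ref{thm:sep}, \ref{thm:stars}, and~\ref{thm:weighted} are proved in Section~\ref{sec:sep}, Theorem~\ref{thm:subdiv} in Section~\ref{sec:subdiv}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.
Section~\ref{sec:concl} lists consequences and open questions.

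\section{Overview}\label{sec:overview}

\subsection{Overview of the Separator Theorem}
We start from the framework of Alon, Seymour, and Thomas~\cite{AST} and Plotkin, Rao, and Smith~\cite{PRS}, which was developed further in~\cite{Le,CLS} and adapted to induced minors in~\cite{FKLL}.
One keeps a partial model of $H$, together with the large component $C$ left after deleting its neighborhood and some further vertices.
In each step one finds a cheap cut in $C$, or a light connected set that extends the model.
For the latter we use a weighted version of the hitting walk of~\cite{CLS}.

The difficulty lies with a branch set that is only weakly attached to $C$.
For minors, one enlarges it up to a small cut.
For induced minors, a branch set can be reached only through its private neighbors, and enlarging it may destroy the private neighbors of the others.
We therefore discard the branch set and pay for the cut.
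This is affordable only if the number of discarded branch sets is bounded in advance.

To get such a bound, we compress an existing separator.
The Gy\'arf\'as path argument gives an induced path, possibly very long, whose neighborhood is a balanced separator.
We cut the path into strands and require every new branch set to use up a fixed share of them.
If we fail to build $H$, then a constant fraction of the strands have been discarded, and the connections we have added are much lighter than these strands.
So we can repeat with a lighter set.
The heavier the current set is, the longer the connections we can allow and the cheaper the cuts are.
Hence the costs of the rounds form a geometric series, and no factor $\log n$ appears.

\subsection{Overview of Excluding a Subdivision}
To find $\dot H$ we need many pairwise non-adjacent connected sets to serve as subdivision vertices.
We measure a vertex set by its \emph{rank}, the number of vertices needed to cut it off from the large component.
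Rank is submodular.
We show that there cannot be many non-adjacent light connected sets whose neighborhoods each increase the rank substantially, as otherwise we could build $\dot H$ from them.
So after deleting a few neighborhoods, all light connected sets have small marginal rank.
This makes longer connections affordable, and we repeat with a larger weight limit and a smaller rank threshold.
The ranks of the deleted sets form a geometric series, whose sum bounds the rank of the whole graph.

\section{Preliminaries}\label{sec:prelim}
We write $[k]=\{1,\dots,k\}$, and $\log$ and $\ln$ for the binary and natural logarithms.
Constants in $\OO(\cdot)$, $\Omega(\cdot)$, and $\Theta(\cdot)$ are absolute.
Our randomized algorithms are always correct and run in expected polynomial time.

\subsection{Graphs}
For $X\subseteq V(G)$, the set $N[X]$ consists of $X$ and its neighbors, and $N(X)=N[X]\setminus X$.
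A set is \emph{connected} if it is non-empty and induces a connected graph.
Sets $X$ and $Y$ \emph{touch} if $N[X]\cap Y\ne\emptyset$.
An \emph{induced minor model} of $H$ is a family of disjoint connected sets $X_v$, $v\in V(H)$, such that distinct $X_u$ and $X_v$ touch exactly when $uv\in E(H)$.

\begin{lemma}\label{lem:degree}
If $H$ has no isolated vertices, then we can compute in polynomial time a graph $H'$ on $h'$ vertices and an integer $d\le h'$ such that $H'$ has maximum degree less than $d$, $H$ is an induced minor of $H'$, $\dot H$ is an induced minor of $\dot H'$, and $h'd\log(2h'/d)=\OO(\kappa(H))$.
\end{lemma}
\begin{proof}
Let $a=\lceil 2e/h\rceil$.
Replace each vertex $v$ by a path on $\lceil\deg(v)/a\rceil$ vertices, each of which receives at most $a$ of the edges at $v$.
Contracting these paths, or their subdivisions, gives back $H$, or $\dot H$.
We have $h\le h'\le2h$, and since $h\le 2e$, the number $d=\min(a+3,h')$ lies between $2e/h$ and $10e/h$.
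Thus $h'd\log(2h'/d)\le20e\log(2h^2/e)$.
\end{proof}

\subsection{Separators and shields}
A vertex set is \emph{large} if it has more than $n/2$ vertices.
Let $\beta(X)$ be the vertex set of the large component of $G\setminus X$, or $\emptyset$ if there is none.
We call $X$ a \emph{balanced separator} if $\beta(X)=\emptyset$.
This is stronger than the common definition with $2n/3$, and our lower bound holds for both.
A \emph{separation} is a partition $(A,S,A')$ of the vertices into three possibly empty sets with no edge between $A$ and $A'$.

We say that $S$ \emph{shields} $X$ if $\beta(S)\cap X=\emptyset$, or equivalently $\beta(S)\subseteq\beta(X)$.
This relation is transitive, and every superset of $X$ shields $X$.
If $S_1$ shields $X_1$ and $S_2$ shields $X_2$, then $S_1\cup S_2$ shields $X_1\cup X_2$.
A set that shields a balanced separator is a balanced separator.
The next lemma is the path argument of Gy\'arf\'as~\cite{Gy}.

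\begin{lemma}\label{lem:gyarfas}
In polynomial time we can find a set $D$ that is empty or induces a path, such that $N[D]$ is a balanced separator.
\end{lemma}
\begin{proof}
Assume $C_0=\beta(\emptyset)\ne\emptyset$ and pick $v_1\in C_0$.
Given an induced path $v_1,\dots,v_i$ such that $N[v_i]$ meets $C_{i-1}$, let $C_i=\beta(N[\{v_1,\dots,v_i\}])$.
If $C_i\ne\emptyset$, then it is a proper subset of the connected set $C_{i-1}$, so we can pick $v_{i+1}\in C_{i-1}\cap N(C_i)$.
This vertex is adjacent to $v_i$ and lies outside $N[\{v_1,\dots,v_{i-1}\}]$, so it extends the induced path.
\end{proof}

\subsection{Optimal transport}
We use the finite case of Kantorovich--Rubinstein duality, which is an instance of linear programming duality.

\begin{proposition}[see~\cite{Vil}]\label{pro:kr}
Let $\nu,\nu'$ be probability distributions on a finite metric space.
The minimum of $\Ex[\dist(x,y)]$ over all couplings of $x\sim\nu$ and $y\sim\nu'$ equals the maximum of $\sum_v f(v)(\nu(v)-\nu'(v))$ over all $1$-Lipschitz functions $f$.
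For rational inputs, an optimal coupling and an optimal $f$ can be computed in polynomial time.
\end{proposition}

\section{Separator Theorem}\label{sec:sep}
Let $G$ have positive vertex weights $w$ of total weight $W$, and give each edge $uv$ the length $(w(u)+w(v))/2$.

\subsection{Cuts, tours, and connectors}
A \emph{state} is a triple $(Z,F,\cB)$, where $Z,F\subseteq V(G)$, all vertices outside $Z$ have weight at most $1$, and $\cB$ is a family of pairwise non-touching connected sets, called \emph{objects}.
Its \emph{deleted set} is $L=Z\cup N[F\cup\bigcup\cB]$, and its \emph{region} is $C=\beta(L)$.
A \emph{gate} of an object $B$ is a vertex of $N(C)$ that lies neither in $Z\cup N[F]$ nor in $N[B']$ for any other object $B'$.
As $N(C)\subseteq L$ and $C\cap N[B]=\emptyset$, every gate of $B$ is in $N(B)$.

A non-empty region $C$ does not change when we shrink $L$ to a set that still contains $N(C)$.
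In particular, it does not change when we discard an object that has no gate.

The random walk in the next proof and its analysis are due to Conroy, Le, and Spalding-Jamieson~\cite{CLS}; see also Lin~\cite{Lin}.
We give all details because we need vertex weights and an algorithm.

\begin{lemma}\label{lem:probe}
Consider a state $(Z,F,\cB)$ with region $C\ne\emptyset$, disjoint non-empty families $\cG_1,\dots,\cG_k\subseteq\cB$, and integers $\lambda\ge1$ and $p\ge k$.
Then one of the following exists, and for rational weights it can be found in randomized polynomial time.
Here $C'$ denotes the region of $(Z\cup S,F,\cB)$.
\begin{enumerate}
\item A \emph{sparse cut}: a set $S\subseteq C$ with $\lambda|S|<w(C\setminus C')$.
\item A \emph{blocking cut} for some $\cG_i$: a set $S\subseteq C$ with $|S|\le W/(\lambda p)$ such that $C'\ne\emptyset$ and no object of $\cG_i$ has a gate in $(Z\cup S,F,\cB)$.
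\item A \emph{tour}: objects $B_1,\dots,B_k$, one from each family in some order, with gates $a_j$ of $B_j$ and neighbors $c_j\in C$ of $a_j$, whose \emph{length} $\sum_{j<k}\dist_{G[C]}(c_j,c_{j+1})$ is at most $16\lambda k(1+\ln(p/k))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T_i$ be the set of vertices of $C$ adjacent to a gate of an object of $\cG_i$.
If $T_i=\emptyset$, then $\emptyset$ is a blocking cut.
So assume that all $T_i$ are non-empty, and that $k\ge2$, since otherwise there is a tour of length $0$.
All distances are taken in $G[C]$.
Call a separation $(A,S,A')$ of $G[C]$ \emph{useful} if
\begin{itemize}
\item[(U1)] $\lambda|S|<\min(w(A\cup S),w(A'\cup S))$, or
\item[(U2)] $\lambda|S|<\min(w(C)/p,w(A'\cup S))$ and $T_i\cap A'=\emptyset$ for some $i$.
\end{itemize}
The set $C'$ is contained in $A$ or in $A'$.
So in case (U1), $S$ is a sparse cut.
In case (U2), $S$ is a sparse cut if $C'\subseteq A$.
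Otherwise it is a blocking cut, because every gate in the new state is also a gate in the old one, and $C'\cap T_i=\emptyset$.
We may therefore stop as soon as we see a useful separation.

\emph{Sweeps.}
Let $\pi(v)=w(v)/w(C)$ for $v\in C$, and let $f\colon C\to\mathbb R$ be $1$-Lipschitz.
Assign to $v$ the closed interval of length $w(v)$ centered at $f(v)$; adjacent vertices get intersecting intervals.
For $t\in\mathbb R$, let $A_t$, $S_t$, and $A'_t$ consist of the vertices whose intervals lie below $t$, contain $t$, and lie above $t$, respectively.
This gives $\OO(n)$ distinct separations, which we call the \emph{sweep} of $f$.
Let $\xi$ be a uniformly random point in the interval of a vertex drawn from $\pi$, and let $\Phi$ be its distribution function.
Then $\Phi$ is continuous and piecewise linear with $\Phi'(t)=|S_t|/w(C)$, and we have $\pi(A_t\cup S_t)\ge\Phi(t)$ and $\pi(A'_t\cup S_t)\ge1-\Phi(t)$.

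If the sweep has no useful separation, then $\lambda\Phi'\ge\min(\Phi,1-\Phi)$.
Choosing $t_0$ with $\Phi(t_0)=1/2$ and integrating, we get $\Pr[|\xi-t_0|>x]\le\exp(-x/\lambda)$.
As $f(v)$ is the mean of $\xi$ given $v$, it follows that
\begin{equation}\label{eq:var}
\sum_{v\in C}\pi(v)(f(v)-t_0)^2\le\Ex[(\xi-t_0)^2]\le2\lambda^2 .
\end{equation}

\emph{Growing the sets $T_i$.}
Let $r=\lambda(1+\ln(p/k))$, and suppose that the sweep of $f=\dist(T_i,\cdot)$ has no useful separation.
For $t\ge0$ we have $T_i\cap A'_t=\emptyset$.
Hence $\lambda\Phi'(t)\ge\max(1/p,\Phi(t))$ whenever $t\ge0$ and $\Phi(t)\le1/2$.
Unless $\Phi(r)\ge1/2$, this gives $\Phi(\lambda)\ge1/p$ and $\Phi(r)\ge(p/k)\Phi(\lambda)$.
In both cases $\Phi(r)\ge1/k$.
Let $U_i=A_t\cup S_t$ for the least $t\ge 0$ with $\Phi(t)\ge1/k$.
Then $\pi(U_i)\ge1/k$, and each vertex of $U_i$ is within distance $r+1/2\le2r$ of $T_i$.

\emph{The walk.}
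Let $\nu_i$ be $\pi$ conditioned on $U_i$.
For non-empty $I\subseteq[k]$, let $\nu_I$ be the average of the $\nu_i$ with $i\in I$, and let $\bar I=[k]\setminus I$.
Choose $i_1\in[k]$ uniformly and $x_1\sim\nu_{i_1}$.
For $s=1,\dots,k-1$, put $I_s=\{i_1,\dots,i_s\}$ and apply Proposition~\ref{pro:kr}, by a fixed deterministic algorithm, to $\nu_{I_s}$ and $\nu_{\bar I_s}$.
Draw $x_{s+1}$ from the optimal coupling conditioned on $x_s$, and then draw $i_{s+1}\in\bar I_s$ with probability proportional to $\nu_{i_{s+1}}(x_{s+1})$.

We have $\Pr[I_s=I,\ x_s=x]=\binom ks^{-1}\nu_I(x)$ for all $I$ of size $s$.
Indeed, if this holds for $s$, then for $i\notin I$,
\[
\Pr[I_s=I,\ i_{s+1}=i,\ x_{s+1}=y]=\binom ks^{-1}\frac{\nu_i(y)}{k-s}=\binom k{s+1}^{-1}\frac{\nu_i(y)}{s+1},
\]
and summing over the last index gives the statement for $s+1$.

Let $g_i=\nu_i/\pi$.
In $L^2(\pi)$ we have $\|g_i\|^2=1/\pi(U_i)\le k$ and $\langle g_i,g_j\rangle\ge0$.
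Write $(\nu_{I_s}-\nu_{\bar I_s})/\pi=\sum_i\alpha_ig_i$, where $\alpha_i=1/s$ for $i\in I_s$ and $\alpha_i=-1/(k-s)$ otherwise.
Since $I_s$ is uniform, $\Ex[\alpha_i^2]=1/(s(k-s))$.
Also $\Ex[\alpha_i\alpha_j]\le0$ for $i\ne j$, by symmetry and $\sum_i\alpha_i=0$.
Thus $\Ex\|\sum_i\alpha_ig_i\|^2\le k^2/(s(k-s))$.

Call step $s$ \emph{ordinary} if the sweep of the optimal function $f$ for $I_s$ has no useful separation.
This depends only on $I_s$.
Given such an $I_s$, the expectation of $\dist(x_s,x_{s+1})$ is $\langle f-t_0,\sum_i\alpha_ig_i\rangle\le\sqrt2\lambda\|\sum_i\alpha_ig_i\|$, by~\eqref{eq:var}.
So the expected total length of the ordinary steps is at most
\[
\sqrt2\lambda k\sum_{s=1}^{k-1}\frac1{\sqrt{s(k-s)}}\le4\sqrt2\lambda k\le6\lambda k .
\]
With probability at least $1/2$, we either see a useful separation or obtain $\sum_s\dist(x_s,x_{s+1})\le12\lambda k$.
We repeat until this happens.
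In the second case, let $c_s$ be a vertex of $T_{i_s}$ closest to $x_s$.
These vertices give a tour of length at most $12\lambda k+4kr\le16kr$.
\end{proof}

A \emph{segment} of a tour is a consecutive part of it, and its length is defined in the same way.

\begin{lemma}\label{lem:connector}
Given a segment with $k$ objects and length $x$, we can find in polynomial time a connected set $Q$, called its \emph{connector}, such that
\begin{enumerate}
\item $Q$ is disjoint from $Z$, from $N[F]$, and from all objects, and the objects it touches are exactly those of the segment,
\item $w(Q)\le x+2k$, and
\item there is $J\subseteq Q$ with $|J|\le4k$ such that $G[Q\setminus J]$ has at most $4k$ components, each a path.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the $k$ gates $a_j$, the vertices $c_j$, and shortest paths in $G[C]$ between consecutive vertices $c_j$.
This connected set has weight at most $x+1+k$.
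Let $Q$ be a minimal connected subset containing the gates.
The first two properties follow from the definitions.

For the third, assume $|Q|\ge2$.
Every vertex of $Q$ other than the $k$ gates is a cut vertex of $G[Q]$.
So the incidence tree between the vertices and the blocks of $G[Q]$ has at most $k$ leaves, and the degrees of its nodes of degree at least three sum to at most $3k$.
Let $J$ consist of the $k$ gates, the vertices in at least three blocks, and the vertices of blocks with at least three vertices.
Then $|J|\le4k$.
Every other vertex of $G[Q]$ is incident with exactly two edges, both of them bridges.
Therefore the components of $G[Q\setminus J]$ are paths, and viewed as edges between vertices of $J$ they form a forest.
So there are fewer than $|J|$ of them.
\end{proof}

\subsection{Compressing a frame}
In this subsection and in Lemma~\ref{lem:bounded}, all weights are rational and at most $1$, and $H$ has maximum degree less than $d$, where $d\le h$.
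Set
\[
p=10^7h,\qquad q=\lceil10^5d(1+\ln(p/d))\rceil,\qquad K=pq=\OO(hd\log(2h/d)).
\]
A \emph{frame} is a set $D\subseteq V(G)$ colored with five colors so that every monochromatic component, called a \emph{piece}, has at most $4q$ vertices or induces a path.
For an integer $\lambda\ge1$, the \emph{$\lambda$-size} of a connected set $B$ is $\lceil w(B)/\lambda\rceil$.
We denote by $\|D\|_\lambda$ the total $\lambda$-size of the pieces of $D$.

\begin{lemma}\label{lem:round}
Given a frame $D$ with $K<\|D\|_\lambda\le2K$, we can find in randomized polynomial time either an induced minor model of $H$, or a frame $D'$ and a set $Z$ with $|Z|\le5W/\lambda$ that satisfy one of the following.
\begin{enumerate}
\item[(a)] $\|D'\|_\lambda\le K/100$, and $N[D\cup D']\cup Z$ is a balanced separator.
\item[(b)] $\|D'\|_\lambda\le\|D\|_\lambda-K/100$, and $N[D']\cup Z$ shields $N[D]$.
\end{enumerate}
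\end{lemma}
\begin{proof}
In this proof, the size of a connected set means its $\lambda$-size.

\emph{Strands.}
We may assume that the pieces of color $1$ have total size at least $K/5$.
Each of them of size at most $4q$ is declared a \emph{strand}.
Each of the others is a path.
Going along it, we repeatedly declare the shortest initial subpath of weight more than $3\lambda$ a strand and skip the next vertex, until weight at most $3\lambda$ remains.
These strands have size exactly $4$, and a path that yields $j$ of them has size between $3j$ and $5j+3\le8j$.

Hence there are at most $2K$ strands, they are pairwise non-touching, and their total size is between $K/10$ and $3K$.
Deleting a subpath of weight more than $3\lambda$ from a path lowers the total size by at least $2$.
So deleting strands of total size $s$ from $D$ leaves a frame and lowers $\|D\|_\lambda$ by at least $s/2$.

\emph{The process.}
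Start from the state in which $Z=\emptyset$, the objects are the strands, and $F$ is the rest of $D$.
Each object will be either a single strand, called \emph{loose}, or a \emph{bundle}, made of strands and a connector.
Bundles are labeled by distinct vertices of $H$, except for at most one \emph{spare} bundle.
As long as the region is non-empty, the loose strands have total size at least $K/20$, and some vertex $v$ of $H$ is not a label, we perform one of the following steps.
In both, Lemma~\ref{lem:probe} is applied with $\lambda$ to families consisting of one object each.
\begin{enumerate}
\item If there is no spare bundle, apply the lemma to all loose strands, with $2K$ in place of $p$.
Suppose that it gives a tour.
As $k(1+\ln(2K/k))\le2K$, its length is at most $32\lambda K$.
Split the tour greedily into minimal segments whose strands have total size at least $q$, leaving a remainder of size less than $q$.
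Each segment has at most $q$ strands, of total size less than $5q$.
There are at least $(K/20-q)/(5q)\ge p/200$ segments, so one of them has length at most $6400\lambda q$.
Merge its strands and its connector into one object, the new spare bundle.
\item If there is a spare bundle, apply the lemma with $p$ to it and to the bundles labeled by neighbors of $v$.
If it gives a tour, add the connector of the whole tour to $F$ and label the spare bundle by $v$.
We call this connector the \emph{hub} of the bundle.
\end{enumerate}
If the lemma gives a cut instead, we add the cut to $Z$.
If the cut is blocking, we also discard the blocked object, whose label (if any) becomes unused.
The region never grows.
Each step shrinks the region, discards an object, or creates or labels a bundle, so there are polynomially many steps.

\emph{The size of $Z$.}
The sparse cuts have at most $W/\lambda$ vertices in total.
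At most $2K$ loose strands are discarded, each at cost at most $W/(2K\lambda)$.
At most $3K/q=3p$ bundles are ever created, and discarding one costs at most $W/(\lambda p)$.
Hence $|Z|\le5W/\lambda$.

\emph{The model.}
Suppose that every $v\in V(H)$ labels a bundle $B_v$, with hub $Q_v$.
Bundles do not touch each other.
A hub is in $F$ from its creation, so no later connector touches it.
Consequently, for $u\ne v$ the hub $Q_v$ touches $B_u$ if and only if $uv\in E(H)$ and $B_u$ was labeled before $B_v$.
The sets $B_v\cup Q_v$ thus form an induced minor model of $H$.

\emph{The new frame.}
Otherwise, let $R$ be the union of all hubs ever created and of the connectors in the at most $h$ remaining bundles.
In the connector of a bundle, give color $2$ to the set $J$ of Lemma~\ref{lem:connector} and color $3$ to the rest.
In a hub, use colors $4$ and $5$ in the same way.
Two connectors of the same kind in $R$ do not touch, and each comes from a segment with at most $q$ objects, so $R$ is a frame.
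A segment with $k$ objects and length $x$ contributes at most $x/\lambda+10k$ to $\|R\|_\lambda$.
For a bundle this is at most $6410q$.
For a hub it is at most $26d(1+\ln(p/d))\le q/1000$, because $k\le d$ and $k(1+\ln(p/k))$ is increasing for $k\le p$.
Therefore
\[
\|R\|_\lambda\le6410qh+3pq/1000\le K/250 .
\]
If the region is empty, then (a) holds with $D'=R$.

In the remaining case, the loose strands have total size less than $K/20$.
The strands in the remaining bundles have total size at most $5qh\le K/100$.
So strands of total size at least $K/25$ were discarded, alone or within bundles.
Delete them from $D$ and add $R$; the result is $D'=F\cup\bigcup\cB$.
The set $R$ does not use color $1$, and it touches no vertex of $D$ of another color because those were in $F$ from the start.
So $D'$ is a frame with $\|D'\|_\lambda\le\|D\|_\lambda-K/50+K/250$.
The final region $\beta(N[D']\cup Z)$ is contained in the initial region $\beta(N[D])$, and (b) follows.
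\end{proof}

\subsection{Constructing the separator}

\begin{lemma}\label{lem:bounded}
In randomized polynomial time we can find an induced minor model of $H$, or a balanced separator $N[D]\cup Z$ with $w(D)\le3K$ and $|Z|\le2005W$.
\end{lemma}
\begin{proof}
We define a recursive procedure $\textsc{Shrink}(D,\lambda)$, where $\lambda\ge1$ is a power of two and $D$ is a frame with $\|D\|_\lambda\le2K$.
It either \emph{halts} the entire algorithm with an answer, or \emph{returns} a pair $(D^*,Z^*)$ such that $w(D^*)\le K$ and $N[D^*]\cup Z^*$ shields $N[D]$.

If $\|D\|_\lambda\le K$, it returns $(D,\emptyset)$ when $\lambda=1$, and the result of $\textsc{Shrink}(D,\lambda/2)$ when $\lambda>1$.
The latter call is valid since $\|D\|_{\lambda/2}\le2\|D\|_\lambda$.
Otherwise it applies Lemma~\ref{lem:round}, and halts if a model is found.
\begin{itemize}
\item In case (b), it computes $(D^*,Z^*)=\textsc{Shrink}(D',\lambda)$ and returns $(D^*,Z^*\cup Z)$.
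\item In case (a), it picks a set $B\subseteq D$ that is a piece with at most $4q$ vertices or an end vertex of a path piece.
It computes $(D_1,Z_1)=\textsc{Shrink}(D\setminus B,\lambda)$ and $(D_2,Z_2)=\textsc{Shrink}(D',\lambda)$.
The set $N[B\cup D_1\cup D_2]\cup Z\cup Z_1\cup Z_2$ shields the balanced separator $N[D\cup D']\cup Z$, and the procedure halts with this set.
\end{itemize}

A call that returns never meets case (a), not even in its recursive calls.
It is thus a single chain of calls with at most $100$ applications of Lemma~\ref{lem:round} for each value of $\lambda$.
The set $Z^*$ that it returns has size at most $\sum_{i\ge0}500W/2^i=1000W$.
Hence an answer produced in case (a) satisfies the claimed bounds.

We call $\textsc{Shrink}$ on the path of Lemma~\ref{lem:gyarfas}, colored with one color, and the least power of two $\lambda\ge n$.
If this call returns, then the returned pair is a valid answer.
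Along nested calls the triple $(\log\lambda,\|D\|_\lambda,|D|)$ decreases lexicographically, so the recursion has polynomial depth.
The calls that do not return form one nested sequence, and each of them starts at most two returning chains.
So the total number of calls is polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $Y$ be the set of vertices of weight more than $1$, so $|Y|\le W$.
Let $H$ have $j$ isolated vertices, and let $H_0$ be the rest of $H$.
Grow an independent set $I$ in $G\setminus Y$ until it is maximal or has $j$ vertices; then $w(I)\le h$.
If $|I|<j$, then $N[I]\cup Y=V(G)$ is the desired separator.
If $|I|=j$ and $H_0$ is empty, then $I$ gives a model of $H$.
Otherwise, apply Lemma~\ref{lem:degree} to $H_0$, and then Lemma~\ref{lem:bounded} to $G\setminus(Y\cup N[I])$ and the resulting graph.
Here $K=\OO(\kappa(H))$.
A model, together with $I$, gives a model of $H$.
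A separator $N[D]\cup Z$ gives the balanced separator $N[D\cup I]\cup Z\cup Y$ of $G$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sep} and~\ref{thm:stars}]
It suffices to separate the large component, so we may assume that $G$ is connected and $n\le m+1$.
For Theorem~\ref{thm:sep}, apply Theorem~\ref{thm:weighted} with $w(v)=(\deg(v)+1)/\ell$ for a rational $\ell=\Theta(\sqrt{m/\kappa(H)})$.
Then $|N[D]|\le\ell w(D)=\OO(\ell\kappa(H))$ and $|Z|=\OO(m/\ell)$.
For Theorem~\ref{thm:stars}, give all vertices the same weight $\Theta(\sqrt{\kappa(H)/n})$ and output $D\cup Z$.
\end{proof}

\section{Excluding a Subdivision}\label{sec:subdiv}

\subsection{Rank}
Let $\sigma$ be the minimum size of a balanced separator of $G$.
The \emph{rank} $\phi(X)$ of $X\subseteq V(G)$ is the minimum of $\sigma/2$ and the least size of a set that shields $X$.
This is a variant of the rank function of a tangle, introduced by Robertson and Seymour~\cite{RS}.
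We have $\phi(X)\le|X|$, and $\phi(X)\le\phi(X')$ whenever $X'$ shields $X$.
In particular, $\phi$ is monotone.
Every balanced separator has rank $\sigma/2$.

\begin{lemma}\label{lem:submod}
The function $\phi$ is submodular.
\end{lemma}
\begin{proof}
We show $\phi(X_1\cup X_2)+\phi(X_1\cap X_2)\le\phi(X_1)+\phi(X_2)$.
If some $\phi(X_i)$ equals $\sigma/2$, this follows from monotonicity.
Otherwise, let $S_i$ be a smallest set shielding $X_i$, and let $C_i=\beta(S_i)$.
As $|S_1\cup S_2|<\sigma$, the set $C_1\cap C_2$ contains the large connected set $\beta(S_1\cup S_2)$.
If a set $A$ contains a large connected set, then $\beta(N(A))\subseteq A$.
So $N(C_1\cap C_2)$ shields $X_1\cup X_2$, and $N(C_1\cup C_2)$ shields $X_1\cap X_2$.
The inequality follows because $N(C_i)\subseteq S_i$ and the function $|N(A)|=|N[A]|-|A|$ is submodular.
\end{proof}

Write $\phi(Y\mid X)=\phi(X\cup Y)-\phi(X)$.
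By Lemma~\ref{lem:submod}, this is subadditive in $Y$ and at most $|Y|$.
We will combine this with a standard way of splitting trees.

\begin{lemma}\label{lem:split}
Let $\Lambda\ge4$.
A connected set $B$ whose vertices have weight at most $1$ is a union of at most $1+4w(B)/\Lambda$ connected sets of weight at most $\Lambda$.
\end{lemma}
\begin{proof}
Take a rooted spanning tree.
While its weight exceeds $\Lambda$, pick a deepest vertex $v$ whose proper descendants have weight at least $\Lambda/4$.
The subtree of each child of $v$ has weight less than $\Lambda/2$, so some of these subtrees have total weight between $\Lambda/4$ and $3\Lambda/4$.
Output them together with $v$, and delete them from the tree, keeping $v$.
Finally output what remains.
\end{proof}

\subsection{Bounding the rank of the whole graph}
We now prove Theorem~\ref{thm:subdiv}.
We may assume that $G$ is connected.
By Lemma~\ref{lem:degree}, it suffices to show that if $H$ has maximum degree less than $d\le h$ and $G$ is $\dot H$-induced-minor-free, then $\sigma=\OO(\sqrt{hd\log(2h/d)\cdot m})$.
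We use new parameters:
\[
\gamma=2000,\quad q=\gamma d,\quad P=\gamma^2hq,\quad \Lambda_0=3\gamma\Bigl(1+\ln\frac{\gamma^2h}{d}\Bigr),\quad \ell=\sqrt{\frac{\gamma(2m+n)}{P\Lambda_0}} .
\]
Let $w(v)=(\deg(v)+1)/\ell$, so that $|N[B]|\le\ell w(B)$ for every set $B$.
For $j\ge0$, let $\Lambda_j=4^j\Lambda_0$ and $\theta_j=\ell\Lambda_0/2^j$.
The total weight $W$ satisfies
\[
\gamma W=P\theta_0=\OO(\sqrt{hd\log(2h/d)\cdot m}).
\]
Suppose for a contradiction that
\begin{equation}\label{eq:contra}
\sigma/2>W+34P\theta_0 .
\end{equation}
We construct sets $X_0\subseteq X_1\subseteq\cdots$ such that
\begin{itemize}
\item[(R1)] $\phi(X_j)\le W+34P(\theta_0-\theta_j)$, and
\item[(R2)] $\phi(N[B]\mid X_j)\le\theta_j$ for every connected $B\subseteq V(G)\setminus X_j$ with $w(B)\le\Lambda_j$.
\end{itemize}
Applying (R2) to single vertices then gives $\sigma/2=\phi(V(G))\le W+34P\theta_0+n\theta_j$, which contradicts~\eqref{eq:contra} for large $j$.

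The set $X_0$ of vertices of weight more than $1$ satisfies both conditions.
Given $X_j$, abbreviate $X=X_j$, $\Lambda=\Lambda_j$, and $\theta=\theta_j$.
By (R2) and Lemma~\ref{lem:split},
\begin{equation}\label{eq:marg}
\phi(N[B]\mid X)\le(1+4w(B)/\Lambda)\,\theta\qquad\text{for every connected }B\subseteq V(G)\setminus X.
\end{equation}
Start with $X'=X$.
While there is a connected set $B\subseteq V(G)\setminus X'$ with $w(B)\le4\Lambda$ and $\phi(N[B]\mid X')>\theta/2$, select it and add $N[B]$ to $X'$.
Let $X_{j+1}$ be the final set $X'$, which satisfies (R2).
By~\eqref{eq:marg}, each selected set has $\phi(N[B]\mid X)\le17\theta$.
So (R1), and with it the theorem, follows from the next claim.

\begin{claim}
Fewer than $P$ sets are selected.
\end{claim}
\begin{proof}
Otherwise, let $\cB_0$ consist of the first $P$ selected sets.
They are pairwise non-touching, and
\begin{equation}\label{eq:gain}
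\phi\bigl(N[\textstyle\bigcup\cB_0]\mid X\bigr)>P\theta/2 .
\end{equation}
Let $\lambda=2^j$, $\tau=\gamma\lambda^3$, and $p=\tau P/q$.
Then $p/q=\gamma^2\lambda^3h/d$, and we have
\begin{equation}\label{eq:par}
W/\lambda=\ell\Lambda P/\tau=P\theta/\gamma\qquad\text{and}\qquad\lambda(1+\ln(p/q))\le\Lambda/\gamma .
\end{equation}

\emph{The process.}
Start from the state $(Z,F,\cB)=(X,\emptyset,\cB_0)$, with all vertices of $H$ \emph{absent}.
A \emph{present} vertex $v$ will have a \emph{hub} $Q_v\subseteq F$ and a \emph{group} of between $q/2$ and $q$ objects that touch $Q_v$.
Groups are disjoint, and objects in no group are \emph{free}.
We repeat the following step as long as the region is non-empty, at least $q^2$ objects are free, and some vertex $v$ is absent.

Apply Lemma~\ref{lem:probe} with $\lambda$ and $p$ to the groups of the present neighbors of $v$ together with $q$ disjoint families of $q$ free objects each.
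The number of families is between $q$ and $2q\le p$.
\begin{itemize}
\item If we get a sparse cut, add it to $Z$.
\item If we get a blocking cut for a family $\cG$ of $g$ objects, add it to $Z$, and let $C$ be the new region.
Discard $r=\lceil g/\tau\rceil$ objects of $\cG$, and add to $Z$ those vertices of $N(C)$ that would otherwise leave the deleted set.
Choose the $r$ objects so as to minimize the number of these \emph{exposed} vertices.
\item If we get a tour, add its connector to $F$ and make it the hub of $v$, which becomes present.
The $q$ free objects on the tour form the group of $v$.
For each present neighbor $u$ of $v$, let $B_{uv}$ be the object on the tour from the group of $u$.
We \emph{retire} $B_{uv}$, that is, remove it from $\cB$ and add its vertices to $F$.
\end{itemize}
After the step, every present vertex whose group has fewer than $q/2$ objects left becomes absent.
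The objects in its group become free, and its former hub stays in $F$.
The region never grows.

At most $P$ objects ever leave $\cB$, so at most $h+2P/q\le3P/q$ hubs are created.
Every other step shrinks the region or discards an object, so the process ends.

\emph{Some vertex is absent at the end.}
Suppose not.
For each edge of $H$, write it as $uv$ so that the current hub $Q_v$ was created after the current hub $Q_u$, and take the object $B_{uv}$ retired at that time.
These objects are distinct and pairwise non-touching.
The hubs are pairwise non-touching because connectors avoid $N[F]$.
The set $B_{uv}$ is disjoint from $Q_u$ and $Q_v$ and touches both.
It touches no hub created after $Q_v$.
If another hub touches it, then $B_{uv}$ was once in the group of that hub and was later freed, so that hub is not current.
We have found an induced minor model of $\dot H$, a contradiction.

\emph{The size of $Z\setminus X$.}
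The sparse cuts have at most $W/\lambda$ vertices in total.
Each blocking cut leads to discarding at least $q/(2\tau)$ objects.
So there are at most $2p$ blocking cuts, with at most $2W/\lambda$ vertices in total.

After a blocking cut no object of $\cG$ has a gate, so a vertex can become exposed only if it is adjacent to at least two objects of $\cG$ and all of them are discarded.
For a uniformly random choice of $r$ objects, this has probability at most $\frac{r(r-1)}{g(g-1)}\le\frac r{g\tau}$.
At most $4\ell\Lambda g$ vertices are adjacent to objects of $\cG$, so the best choice exposes at most $4\ell\Lambda r/\tau$ vertices.
Over the whole process this sums to at most $4\ell\Lambda P/\tau$.
By~\eqref{eq:par}, we get $|Z\setminus X|\le7P\theta/\gamma$.

\emph{The rank of the final deleted set $L$.}
By Lemma~\ref{lem:connector} and~\eqref{eq:par}, each hub $Q$ avoids $X$ and has weight at most $36\lambda q(1+\ln(p/q))\le36q\Lambda/\gamma$.
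So~\eqref{eq:marg} gives $\phi(N[Q]\mid X)\le145q\theta/\gamma$, and the sum over all hubs is at most $435P\theta/\gamma$.
If $y$ is the number of members of $\cB_0$ that were not discarded, then
\[
\phi(L\mid X)\le442P\theta/\gamma+17y\theta .
\]
If the final region is empty, then $L$ is a balanced separator.
Then $\sigma/2=\phi(L)\le\phi(X)+18P\theta$, contradicting (R1) and~\eqref{eq:contra}.

Otherwise fewer than $q^2$ objects are free, at most $hq$ are in groups, and at most $3dP/q$ were retired.
Thus $y\le5P/\gamma$ and $\phi(L\mid X)\le527P\theta/\gamma<P\theta/2$.
But the region never grew, so $L$ shields $X\cup N[\bigcup\cB_0]$.
This contradicts~\eqref{eq:gain}.
\end{proof}

\section{Lower Bound}\label{sec:lower}
We count the induced minors of an expander, as Chuzhoy and Nimavat~\cite{CN} did for minors, and then blow up its vertices into cliques.
We use the standard fact that there is $\delta\in(0,0.1)$ such that for every large even $s$, some cubic graph on $s$ vertices has a component with at least $0.9s$ vertices after deleting any $\delta s$ or fewer vertices.

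\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $2^y$ be the number of isomorphism types of bipartite graphs with $h$ vertices and at most $e$ edges.
We first show that $\kappa=\OO(h+y)$.
Let $a=\min(\lfloor h/2\rfloor,\lfloor e/8\rfloor)$.
If $a<128$, then $e=\OO(1)$ and $\kappa=\OO(h)$.
Otherwise let $b=\min(\lfloor e/a\rfloor,\lfloor a/4\rfloor)\ge8$.
Consider the bipartite graphs with two sides of size $a$ and all degrees on one side equal to $b$, padded with isolated vertices.
They show that
\[
y\ge\log\Bigl(\tbinom ab^a/(2a)!\Bigr)\ge ab\log(a/b)-2a\log(2a)\ge\tfrac12ab\log(a/b),
\]
where we used $b\log(a/b)\ge8\log(a/8)\ge4\log(2a)$.
If $a=\lfloor h/2\rfloor$, then $b=\Theta(e/h)$ and $a/b\ge4$, so $y=\Omega(e\log(h^2/e))$.
If $a=\lfloor e/8\rfloor$, then $y=\Omega(e\log e)$, while $e\log(h^2/e)=e\log e+2e\log(h/e)\le e\log e+2h$.
In both cases $\kappa=\OO(h+y)$.

We can therefore choose an even $s=\Theta(\kappa)$ with $s<\max(h/2,y/9)$.
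Let $G_1$ be a cubic graph on $s$ vertices as above.
Obtain $G_t$ by replacing each vertex by a clique of size $t$ and each edge by a complete bipartite graph.
The graph $G_2$ has $2s$ vertices and $7s$ edges, and hence at most $2^{9s}$ induced minors.
Since $2s<h$ or $9s<y$, some bipartite graph $H$ with $h$ vertices and at most $e$ edges is not an induced minor of $G_2$.

Suppose that some $G_t$ has an induced minor model of $H$.
As $H$ has no triangle, each of the $s$ cliques meets at most two branch sets.
Vertices of the same clique have the same closed neighborhood, so we may keep just one vertex from each non-empty intersection of a clique with a branch set.
This gives a model of $H$ in $G_2$, a contradiction.

Finally, $G_t$ has $\Theta(st^2)$ edges.
A set of at most $\delta st$ vertices contains at most $\delta s$ of the cliques entirely, so deleting it leaves a component with at least $(0.9-\delta)st>2st/3$ vertices.
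\end{proof}

\section{Conclusion}\label{sec:concl}
We determined, up to a constant factor, how the separator size of $H$-induced-minor-free graphs depends on the numbers of vertices and edges of $H$, and showed that $\OO_H(\sqrt n)$ stars suffice to cover a balanced separator.

By Theorem~\ref{thm:sep}, an $n$-vertex expander of bounded degree contains every $H$ with $\kappa(H)\le cn$ as an induced minor, where $c>0$ depends on the degree and the expansion.
This includes all graphs with at most $c'\sqrt n$ vertices, and all graphs with at most $c'n/\log n$ vertices and edges, for some $c'>0$.
The latter improves the bound of order $n/\log^2n$ in~\cite{KL} and matches the optimal bound for ordinary minors~\cite{CN,Kri}.

Two questions about $\dot K_h$-induced-minor-free graphs remain.
First, our proof of Theorem~\ref{thm:subdiv} does not give a polynomial-time algorithm, and the algorithm of Theorem~\ref{thm:sep} guarantees only $\OO(h\sqrt{m\log h})$ for these graphs.
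Can a separator of size $\OO(h\sqrt m)$ be found efficiently?
Second, Theorem~\ref{thm:stars} gives separators covered by $\OO(h\sqrt{n\log h})$ stars, and we do not know whether $\OO(h\sqrt n)$ stars suffice.

\end{document}
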